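\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\oz}{\mathfrak{o}_z}
\newcommand{\og}{\mathfrak{o}_\gamma}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{problem}{Problem}[section]

\title{On Nikodym-type sets for curves in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
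Chang, Chen, Guo, Shen, Yang and Zahl showed that an analytic family of plane curves, indexed by points of the plane, has Nikodym-type sets only if its curves are reused. We study the same question for curves in $\RR^3$.

Our main result is that thin ribbons are the only obstruction to smoothing. If a measure on smooth space curves gives each ribbon a mass smaller than its volume by a small power, then the induced measure on $\RR^3$ is absolutely continuous and has high frequency decay. There is no curvature hypothesis and no bound on the number of parameters. In the other direction, we use ribbons to build Nikodym-type sets, even for families in which no curve and no surface is reused. Together these results characterize the algebraic families of space curves that admit Nikodym sets, provided that no surface contains a two-parameter subfamily.
\end{abstract}

\section{Introduction}

\subsection{Statement of the problem}
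A planar null set can contain a punctured line through almost every point of a square \cite{Nik27}, but it cannot contain a circle centered at each of those points \cite{Bou86,Mar87}. Chang, Chen, Guo, Shen, Yang and Zahl \cite{CCG26} recently accounted for this difference in all analytic families of plane curves indexed by points of the plane. Such null sets exist only when one curve serves a continuum of indices, which they call \emph{curve reuse}. When there is no reuse, a multi-parameter local smoothing estimate rules them out.

In this paper we consider curves in three dimensions. We adapt the definitions of \cite{CCG26} as follows.

\begin{definition}
Let $W\subset\RR^n\times\RR^d$ be open, with points $w=(z,u)$, and let $\pi_z(z,u)=z$. An analytic map $\gamma=(\gamma_1,\gamma_2)\colon[0,1]\times W\to\RR^2$ defines a \emph{family of space curves} $\Gamma$, with members
\[
\beta_w=\{(t,\gamma(t,w))\colon 0\le t\le1\}.
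\]
The family is \emph{algebraic} if $W$ and $\gamma$ are semialgebraic. It \emph{admits Nikodym sets} if there is a Borel null set $E\subset\RR^3$ such that $\pi_z\{w\colon\mathcal H^1(\beta_w\cap E)>0\}$ has positive measure.
\end{definition}

Both halves of the planar theory have to change. A space curve has a circle of normal directions, and the direction in which a function oscillates may vary along the curve with no regularity. This puts the problem of nonexistence close to the Kakeya problem in $\RR^3$, with the added difficulty that a loss of $\delta^\eps$ cannot be tolerated. On the side of existence, we will see that reuse is no longer needed.

\subsection{Ribbons and high frequency decay}
We use coordinates $(t,x,y)$ on $\RR^3$.

\begin{definition}
A \emph{ribbon} of degree $m$, length $|J|$, width $\theta\le1$ and thickness $\delta\le1$ is a set
\[
R=\{(t,x,y)\colon t\in J,\ |x-x_0(t)|\le\theta,\ |y-P(t,x)|\le\delta\},
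\]
or a set of this form with $x$ and $y$ interchanged. Here $J\subset[0,1]$ is an interval, and $x_0,P$ are polynomials of degree at most $m$. A curve \emph{runs along} $R$ if its part over $J$ lies in $R$.
\end{definition}

Tubes and neighbourhoods of surfaces are the two extreme kinds of ribbon. Let $\Pi_j$ be the Littlewood--Paley projection on $\RR^2$ to frequencies of size $2^j$.

\begin{theorem}\label{mainThm}
Let $\mu$ be a Borel probability measure on a bounded subset of $C^\infty([0,1],\RR^2)$, and let $\mu_t$ be the distribution of $\gamma(t)$ under $\mu$. Suppose there are $\alpha>0$ and constants $C_m$ such that
\begin{equation}\label{ribbonHyp}
\mu\{\gamma\colon\gamma\text{ runs along }R\}\le C_m(\theta\delta)^{1+\alpha}
\end{equation}
for every $m$ and every ribbon $R$ of degree $m$, width $\theta$, thickness $\delta$ and length at least $(\theta\delta)^\alpha$. Then there is $\eta>0$ such that
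\[
\int_0^1\Vert\Pi_j\mu_t\Vert_{L^1(\RR^2)}\,dt\lesssim2^{-\eta j},\qquad j\ge1.
\]
In particular, $\mu_t$ is absolutely continuous for a.e.~$t$, and each null set in $\RR^3$ meets $\mu$-a.e.~curve in zero length.
\end{theorem}

The exponent $1$ is critical. For any smaller exponent, parallel lines through a planar Cantor set of dimension close to $2$ satisfy \eqref{ribbonHyp}.

The planar counterpart of Theorem \ref{mainThm} goes back to Wolff \cite{Wol00} for circles, and is contained in the local smoothing estimate of \cite{CCG26} in general. In higher codimension, results of this kind are known for families with a special curvature structure. Examples are dilates of a nondegenerate curve \cite{GOS26} and projections onto osculating planes \cite{GGW24,JO26}. Condition \eqref{ribbonHyp} is a form of the polynomial Wolff axioms of Guth and Zahl \cite{GZ18}. For lines in $\RR^3$, Wang and Zahl \cite{WZ25} proved the sharp volume bound under axioms of this type, and there are now dimension bounds for several classes of curved Kakeya sets \cite{Nad26,HJ26}. Those bounds lose a factor $\delta^\eps$, so they do not distinguish null sets of full dimension from sets of positive measure.

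\subsection{Nikodym sets without reuse}
One might expect that in $\RR^3$ a Nikodym set must reuse either a curve or a surface, as in Bourgain's compression example \cite{Bou91}. This is false.

\begin{example}\label{exotic}
Let $z\in\RR^3$, let $u$ be an antisymmetric $3\times3$ matrix, and put $M_{ij}=\frac12z_iz_j+u_{ij}$. With $(a_j)=(0,1,3)$ and $(b_i)=(0,7,14)$, define
\[
\gamma(t,z,u)=\Big(\sum_jz_jt^{a_j},\ \sum_{i,j}M_{ij}t^{b_i+a_j}\Big).
\]
Each curve determines $z$, so no curve is reused. We show in Section \ref{exampleSection} that no analytic subfamily in which $z$ has two independent parameters lies in a surface. We also show that this family admits Nikodym sets.
\end{example}

What is reused here is a ribbon of width $r$ and thickness $r^2$. It has volume about $r^3$, and it serves an $r$-ball of indices $z$. These ribbons follow a non-integrable distribution on $W$, so they do not fit together into surfaces.

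\subsection{Which families of space curves admit Nikodym sets?}
A \emph{subfamily} of $\Gamma$ is a family $\tilde\gamma(t,z,v)=\gamma(t,z,U(z,v))$, where $U$ is analytic on a connected open subset of $\RR^n\times\RR^{d'}$ and $d'\ge0$.

\begin{definition}
A \emph{cell} of a family is an analytic map $\Phi(r,w,s)\in W$ with $\Phi(0,w,0)=w$. It is defined for $w$ in an open ball and $(r,s)\in\RR\times\RR^n$ near $0$. The cell is \emph{small} if $\Phi(0,w,s)=w$ for all $s$. Let $\oz$ be the largest power of $r$ that divides $\det\partial_s(\pi_z\Phi)$; we require it to be finite. Let $\og\le\infty$ be the largest power of $r$ that divides all $2\times2$ minors of $\partial_s[\gamma(t,\Phi)]$.

We say that $\Gamma$ has \emph{ribbon reuse} if some subfamily $\tilde\gamma$ has a small cell with $\og\ge\oz$. If $\tilde\gamma$ does not depend on $v$, we require the inequality to be strict.
\end{definition}

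Thus a cell serves a set of indices of measure about $r^{\oz}$, and its curves occupy volume about $r^{\og}$. When $n=2$ the cell $w+(rs,0)$ has $\og\ge\oz$, which is the situation of Wisewell's construction \cite{Wis04}.

\begin{theorem}\label{classification}
Let $\Gamma$ be a family of space curves.
\begin{enumerate}[(A)]
\item If $\Gamma$ has ribbon reuse, then it admits Nikodym sets.
\item If $\Gamma$ is algebraic and admits Nikodym sets, then some subfamily has a cell with $\og\ge\max(\oz,1)$.
\item Suppose that $\Gamma$ is algebraic and that no surface contains a two-parameter subfamily. Precisely, suppose there is no two-dimensional analytic submanifold of $W$ on which $d_w\gamma_1\wedge d_w\gamma_2$ vanishes for all $t$. Then $\Gamma$ admits Nikodym sets if and only if it has ribbon reuse.
\end{enumerate}
\end{theorem}

The following first-order condition plays the role of cinematic curvature. It allows any number of free parameters.

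\begin{corollary}
Let $\Gamma$ be algebraic and let $n\ge3$. Suppose that for every two-plane tangent to $W$ there is a $t$ for which $d_w\gamma_1\wedge d_w\gamma_2$ does not vanish on that plane. Then $\Gamma$ does not admit Nikodym sets.
\end{corollary}

Indeed, regard a small cell of a subfamily as a map into $W$. By hypothesis the $2\times2$ minors of its $s$-derivative are $O(r^{\og})$. Its entries are $O(r)$, so $\oz>\og$.

Our characterization is not complete for all families. A cell with $\og>\oz$ can be made small by recentering at a generic $s$ and substituting $(r^{n+1},rs)$ for $(r,s)$. So Theorem \ref{classification} decides every algebraic family outside the borderline case $\og=\oz$, and it decides that case under the hypothesis of (C). We do not prove (B) or (C) for transcendental families.

\begin{problem}
Which families admit Nikodym sets when a cell that is not small has $\og=\oz>0$? What happens in $\RR^4$ and above?
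\end{problem}

\subsection{Structure of the paper}
The proof of Theorem \ref{mainThm} uses three deep results: the planar local smoothing estimate of \cite{CCG26}, Bourgain's discretized sum-product theorem \cite{Bou10}, and the Kakeya maximal estimate in all dimensions from the recent manuscript \cite{Ope26}.

The plan is to grow thin pieces of surface around the curves. They play the role of the grains in \cite{KLT00,WZ25}. If many such pieces cross, then at a suitable scale the configuration is nearly invariant under vertical translation. A Fourier transform then produces a function on the plane that correlates with polynomial phases along many lines. In Section \ref{phaseSection} we show that these phases come from a single polynomial, whose graph is a larger piece of surface.

Sections \ref{toolSection} and \ref{leafSection} set up the multi-scale argument, and Section \ref{mainSection} proves Theorem \ref{mainThm}. In Section \ref{classSection} we prove Theorem \ref{classification} and verify Example \ref{exotic}.

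\section{Polynomial phases along lines}\label{phaseSection}
Write $e(\tau)=e^{2\pi i\tau}$, and identify $L=(s,c)$ with the line $\{(t,c+st)\}$. The goal of this section is the following inverse theorem.

\begin{proposition}\label{inverse}
Given $m,A,\sigma,\kappa>0$, there is $\kappa_0>0$ such that the following holds for large $N$. Let $\nu$ be a probability measure on $[-A,A]$ with $\nu(J)\le N^{\kappa_0}|J|^\sigma$ for intervals of length $|J|\ge N^{-A}$. Measure sets of lines by $d\nu(s)\,dc$. Let $\LL\subset[-A,A]^2$. Let $p_L$ be polynomials of degree at most $m$ with coefficients at most $N^A$, depending only on the square of an $N^{-A}$-grid that contains $L$. Suppose that $\Vert F\Vert_{L^2(\RR^2)}\le1$ and
\begin{equation}\label{inverseHyp}
\int_{\LL}\Big|\int_0^1F(t,c+st)e(-p_L(t))\,dt\Big|^2d\nu(s)\,dc\ge N^{-\kappa_0}.
\end{equation}
Then there is a polynomial $P$ of degree $O_m(1)$ such that $p_L(t)-P(t,c+st)$ has oscillation at most $N^\kappa$ on $[0,1]$, for a set of $L\in\LL$ of measure at least $N^{-\kappa}$.
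\end{proposition}

We use the Pl\"unnecke--Ruzsa inequalities and Ruzsa's covering lemma \cite{TV06}. We use the Balog--Szemer\'edi--Gowers theorem in the form that retains a polynomial fraction of the given pairs \cite{Bou10}. We also need Bourgain's sum-product theorem \cite{Bou10}, in the following form (see also \cite{HS21}).

\begin{theorem}\label{sumProduct}
Given $\sigma,\kappa>0$, there are $l$ and $\kappa_0>0$ such that the following holds for small $\delta$. Suppose that for each $r\in[\delta,1]$, at least $\delta^{\kappa_0}r^{-\sigma}$ intervals of length $r$ are needed to cover $T\subset[-1,1]$. Then each point of $[0,\delta^\kappa]$ is within $\delta$ of a signed sum of at most $l$ products of at most $l$ elements of $T$.
\end{theorem}

\subsection{Reductions}
By compactness it suffices to consider a sequence with $N\to\infty$ and $\kappa_0\to0$, and to obtain the conclusion with $\kappa=o(1)$ along a subsequence. In this section a number is \emph{large} if its modulus is at least $N^{-o(1)}$. A set is \emph{dense} if its measure is large. We write $a\simeq b$ if $|a-b|\le N^{o(1)}$.

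Variables range over sets of diameter $N^{o(1)}$, and polynomials have degree $O_m(1)$. By Remez's inequality, a polynomial that is $\simeq0$ on a dense set is $\simeq0$ everywhere. By van der Corput's lemma, if $R$ is a polynomial and the integral of $e(R)$ over a box is large, then $R\simeq\text{const}$.

A \emph{system of degree $m$} is a dense set $\LL$ with polynomials $p_L$ of degree at most $m$ and size $N^{O(1)}$, such that:
\begin{itemize}
\item for each $s$, the map $c\mapsto p_{(s,c)}$ is a step function with $N^{O(1)}$ steps;
\item for some $F$ with $|F|\le1$, supported in $0\le t\le1$, the inner integral in \eqref{inverseHyp} is large for all $L\in\LL$.
\end{itemize}
Dense subsets of systems are systems. We may also alter each $p_L$ by a polynomial that is $\simeq$ a constant: pigeonhole the alterations and absorb the common one in $F$.

Put $v_s=(1,s)$ and $\LL_s=\{c\colon(s,c)\in\LL\}$. For $\bx=(t,c+st)$ put $p_s(\bx)=p_{(s,c)}(t)$ and $H_s(\bx)=p_{(s,c)}'(t)$. A system is \emph{integrable} if there is a polynomial $P$ with $H_s\simeq v_s\cdot\nabla P$ on a dense set of its lines. We will prove that every system is integrable.

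We first check that \eqref{inverseHyp} gives a system. For a function $\alpha_s(c)$ on $\LL$, put $G_s^\alpha=\alpha_s(c)e(p_s)1_{[0,1]}(t)$ and $G^\alpha=\int G^\alpha_s\,d\nu(s)$. Then
\[
|\langle G^\alpha_s,G^\alpha_{s'}\rangle|\le\min\big(\Vert\alpha_s\Vert_2\Vert\alpha_{s'}\Vert_2,\ |s-s'|^{-1}\Vert\alpha_s\Vert_1\Vert\alpha_{s'}\Vert_1\big).
\]
Let $\alpha$ be the inner integral in \eqref{inverseHyp}, so $\Vert\alpha_s\Vert_2\le1$. Its part $\alpha^>$ of modulus greater than $M\in[1,N^A]$ satisfies
\[
\int|\alpha^>|^2=\langle F,G^{\alpha^>}\rangle\lesssim(N^{o(1)}M^{-\sigma}+M^{-1})^{1/2}.
\]
This is negligible for a suitable $M=N^{o(1)}$, so $\alpha$ is large on a dense set. Replace $\alpha$ by its phase on this set and by zero elsewhere. Then $\Vert G^\alpha\Vert_2$ is large, and the bounded function $G^\alpha$ can serve as $F$ on a dense set of lines.

For any system, $\Vert G^\alpha\Vert_2$ is large for some $\alpha$ with $|\alpha|=1_\LL$. Expand the square, and write the cutoff in $t$ as a Fourier integral. We find a dense set of pairs $(s,s')$, with $s-s'$ large, such that
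\begin{equation}\label{pair}
\iint\alpha_s(c)\overline{\alpha_{s'}(c')}\,e(p_s-p_{s'}+\omega t)\,dc\,dc'\quad\text{is large for some }\omega\simeq0.
\end{equation}
The integrand is evaluated where the lines $(s,c)$ and $(s',c')$ meet, so $t=(c'-c)/(s-s')$.

\subsection{An additive lemma}
The next lemma is where the sum-product theorem enters. It excludes approximate derivations of $\RR$, which resemble the $SL_2$ example of Katz and Zahl \cite{KZ19}. The idea of using sums and products to reach an almost additive map on a whole interval is taken from He and de Saxc\'e \cite{HS21}.

\begin{lemma}\label{additive}
Let $\xi\colon\RR^2\to\RR^2$. Suppose that
\[
v_s\cdot\xi(\bx)\simeq\psi_s(c)+R_s(\bx),\qquad\bx=(t,c+st),
\]
on a dense set $\mathcal D$ of pairs $(s,\bx)$. Here $R_s$ is a polynomial, $\psi_s$ is piecewise polynomial with $N^{O(1)}$ pieces, and both have size $N^{O(1)}$. Then there is a polynomial map $\Xi$ with $\xi\simeq\Xi$ on a dense subset of $\mathcal D$.
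\end{lemma}

\begin{proof}
By H\"older's inequality we can fix $s_1,s_2,s_3$ and shrink $\mathcal D$ so that, for $(s,\bx)\in\mathcal D$, the hypothesis also holds at each $(s_i,\bx)$. By the Frostman condition we may assume that the four slopes have large differences. Use coordinates $\bx=x_1v_{s_1}+x_2v_{s_2}$. Let $\tau$ and $\tau_3$ be the slopes of $v_s$ and $v_{s_3}$ in these coordinates. Eliminating $\xi$ gives
\begin{equation}\label{threeTerm}
\psi(x_2)+\tau\tilde\psi(x_1)\simeq\psi^\tau(x_2-\tau x_1)+R^\tau(\bx)\quad\text{on }\mathcal D,
\end{equation}
where $\psi,\tilde\psi$ come from $\psi_{s_1},\psi_{s_2}$ and $R^\tau$ is a polynomial. It suffices to show that $\psi$ and $\tilde\psi$ are $\simeq$ polynomials on a dense subset of $\mathcal D$.

By Cauchy--Schwarz, a dense planar set contains a dense set of parallelepipeds with edges parallel to $(1,0)$, $(0,1)$ and $(1,\tau)$. Differencing \eqref{threeTerm} along them gives $\partial_1\partial_2(\partial_1+\tau\partial_2)R^\tau\simeq0$. After changing $\psi^\tau$, we may therefore take $R^\tau=A^\tau(x_1)+B^\tau(x_2)$. After subtracting polynomials from $\psi$ and $\tilde\psi$, we may take $R^{\tau_3}=0$.

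Let $Y$ and $\tilde Y$ be the graphs $\{(x_2,\psi(x_2))\}$ and $\{(-x_1,\tilde\psi(x_1))\}$, thickened to unions of $N^{-C}\times1$ rectangles. Apply the Balog--Szemer\'edi--Gowers theorem to \eqref{threeTerm} at $\tau_3$, using only those $\bx$ that occur with a dense set of $s$. We can restrict the domains of $\psi,\tilde\psi$ so that $\mathcal D$ stays dense and
\[
|Y+\tau_3\tilde Y|\le N^{o(1)}.
\]
Every fixed iterated sum or difference of $Y$, or of $\tilde Y$, then has measure at most $N^{o(1)}$.

For a dense set of $\tau$, \eqref{threeTerm} and Cauchy--Schwarz show that the second difference of $\psi-B^\tau$ is $\simeq0$ on a dense set of additive quadruples. All second differences of $\psi$ lie in $N^{o(1)}$ unit intervals, since $|3Y-2Y|\le N^{o(1)}$. By Remez's inequality, $B^\tau$ is $\simeq$ an affine function. The same holds for $A^\tau$. Write
\[
g(\tau,c)=\begin{pmatrix}\tau&0\\c&\tau\end{pmatrix}.
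\]
Now \eqref{threeTerm} says that $Y$ and some $g(\tau,c)\tilde Y$ have large common additive energy. Both have small doubling, so their sum has measure at most $N^{o(1)}$.

Call $g(\tau,c)$ \emph{good} if $g(\tau,c)Y$ is covered by $N^{o(1)}$ translates of $Y-Y$. By Ruzsa's triangle inequality and covering lemma, for a dense set of $s$ there is a good matrix with diagonal entry $\tau/\tau_3$. Good matrices have three further properties.
\begin{itemize}
\item Sums, differences and products of boundedly many good matrices are good.
\item $g(\tau,0)$ is good if $|\tau|\le N^{-C'}$, for $C'$ large.
\item If $g(0,c)$ is good, then $c\simeq0$. Indeed, $|Y+g(0,c)Y|\ge|c|\,|\operatorname{dom}\psi|^2$.
\end{itemize}
Apply Theorem \ref{sumProduct} at scale $N^{-C'}$, with a smaller $\sigma$, to differences of the diagonal entries. Letting $\kappa\to0$ slowly, we get $\rho=N^{-o(1)}$ and a good matrix $g(\tau,c(\tau))$ for every $\tau\in[0,\rho]$. Goodness forces $|c(\tau)|\le N^{O(1)}$.

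The function $c_1(\tau)=c(\tau)-\tau c(\rho)/\rho$ satisfies $2c_1(\tau)\simeq c_1(2\tau\bmod\rho)$, by the first and third properties. Taking the supremum gives $c_1\simeq0$. Hence $|Y+\tau g_1Y|\le N^{o(1)}$ for all $\tau\in[\rho/2,\rho]$, where $g_1=g(1,c(\rho)/\rho)$.

By Cauchy--Schwarz, $y_1+\tau g_1(y_2-y_3)\in Y$ for a dense set of $(\tau,y_1,y_2,y_3)\in[\rho/2,\rho]\times Y^3$. Fix $y_1,y_2,y_3$ so that $y_2-y_3$ has large first coordinate and a dense set of $\tau$ remains. Then $\psi$ is $\simeq$ an affine function on a dense set. By the covering lemma, $Y$ and $\tau_3\tilde Y$ are each covered by $N^{o(1)}$ translates of a strip of vertical width $1$. One more pigeonholing finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{inverse}}
We show that every system is integrable, by a differencing scheme in the manner of Gowers \cite{Gow01}. Systems of degree $0$ are integrable. Let $m\ge1$, and let $\ell_s(c)$ be the coefficient of $t^m$ in $p_{(s,c)}$. Say that the system has \emph{order} $j$ if, for a dense set of $s$, the $j$-th difference $\Delta^j\ell_s$ is $\simeq0$ on a dense set of $j$-dimensional additive cubes with vertices in $\LL_s$.

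\medskip\noindent{\bf Step 1. The order is at most $m+1$.}
In \eqref{pair}, $p_{s'}$ is a polynomial of degree at most $m$ in $c$, and $p_s$ is one in $c'$. Apply Cauchy--Schwarz $m+1$ times in $c$. This removes $p_{s'}$, and van der Corput's lemma in $c'$ shows that the system has order $m+1$.

A system of order $0$ can be altered, on a dense subset, to one of degree $m-1$. So we may induct on the degree and then on the order $j\ge1$.

\medskip\noindent{\bf Step 2. Differencing lowers the order.}
For $\mathbf h\in\RR^2$, let $\LL^{\mathbf h}$ be the set of $L$ such that $L,L+\mathbf h\in\LL$ and $F(\cdot+\mathbf h)\overline F$ has large correlation with $e(p_s(\cdot+\mathbf h)-p_s)$ along $L$. If $L,L'\in\LL$ are parallel, the integral of this correlation over $\{\mathbf h\colon L+\mathbf h=L'\}$ is a product of two large numbers. So $L\in\LL^{\mathbf h}$ for a dense subset of that line.

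For a dense set of $(s,d)$, the function $\ell=\ell_s(\cdot+d)-\ell_s$ has $\Delta^{j-1}\ell\simeq0$ on a dense set of cubes in $\LL_s\cap(\LL_s-d)$. Let $\varphi$ be a Gaussian of suitable width $N^{o(1)}$. For $w\ge0$ put
\[
\Vert w\Vert=\Big(\int_{\text{cubes}}\varphi(\Delta^{j-1}\ell)\prod_{\text{vertices }c}w(c)\Big)^{2^{1-j}}.
\]
This is monotone in $w$. It is also subadditive: it is linear if $j=1$, and otherwise it is an $L^{2^{j-1}}(\widehat\varphi\,d\lambda)$ norm of Gowers seminorms of $w\,e(\lambda\ell)$. The indicator of $\LL_s\cap(\LL_s-d)$ is at most $N^{o(1)}$ times an average of the indicators of $\LL^{\mathbf h}_s$, over those $\mathbf h$ that shift $c$ by $d$.

It follows that $\LL^{\mathbf h}$ is a system of order $j-1$ for a dense set of $\mathbf h$. By induction there are polynomials $P_{\mathbf h}$ with
\begin{equation}\label{diffRel}
H_s(\bx+\mathbf h)-H_s(\bx)\simeq v_s\cdot\nabla P_{\mathbf h}(\bx)
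\end{equation}
for a dense set of $(s,\bx,\mathbf h)$.

\medskip\noindent{\bf Step 3. The derivatives $H_s$ come from a polynomial vector field.}
Prune so that each pair $(s,\bx+\mathbf h)$ in \eqref{diffRel} occurs with a dense set of $\bx$. For a dense set of $s$, Cauchy--Schwarz gives $\mathbf h$ and $\mathbf h+\tau v_s$, with $\tau$ large, that share a dense set of $\bx$. Subtracting the two relations, we see that $H_s(\cdot+\tau v_s)-H_s$ is $\simeq$ a polynomial on a dense set of lines. Write this polynomial as $R_s(\cdot+\tau v_s)-R_s$. Since $H_s$ is a polynomial along each line, $H_s\simeq\psi_s(c)+R_s$ on these lines.

By the pruning, \eqref{diffRel} still holds on a dense set when $\bx+\mathbf h$ is restricted to these lines. Now fix $\bx=\bx_0$, and put $\lambda_s=H_s(\bx_0)$ and $\xi(\bx_0+\mathbf h)=\nabla P_{\mathbf h}(\bx_0)$. On a dense set,
\[
\lambda_s+v_s\cdot\xi\simeq H_s\simeq\psi_s(c)+R_s.
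\]
By Lemma \ref{additive}, $H_s\simeq\lambda_s+v_s\cdot\Xi$ on a dense set of lines, for a polynomial map $\Xi$.

\medskip\noindent{\bf Step 4. The vector field is a gradient.}
Restrict to these lines and alter $p_L$ so that equality holds. Apply Cauchy--Schwarz to \eqref{pair} once in each variable. The phase that remains is the integral of $\operatorname{curl}\Xi$ over a parallelogram, so $\operatorname{curl}\Xi\simeq0$. Thus $\Xi\simeq\nabla P$ for a polynomial $P$. After multiplying $F$ by $e(-P)$ and altering again, we may assume $p_L(t)=\lambda_st$.

Now \eqref{pair} factors. It shows that $\alpha_{s'}$ has a large Fourier coefficient at a frequency $\simeq(\lambda_s-\lambda_{s'})/(s-s')$. Fix $s'$. By Plancherel's theorem these frequencies lie in $N^{o(1)}$ unit intervals. So $\lambda_s\simeq v_s\cdot\xi_0$ for a fixed $\xi_0$ and a dense set of $s$, and the system is integrable. \qed

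\section{Discretization, and consequences of planar local smoothing}\label{toolSection}
Call $f\colon[0,1]\times\RR^2\to\CC$ a \emph{$\delta$-wave} if $|f|\le1$ and each $f(t,\cdot)$ has Fourier support in $\{|\xi|\lesssim\delta^{-1},\ |\zeta|\sim\delta^{-1}\}$. Here $(\xi,\zeta)$ is dual to $(x,y)$. We write curves as $\gamma=(x,y)$, and we call $x$ horizontal and $y$ vertical. Theorem \ref{mainThm} will follow from the next result.

\begin{theorem}\label{discrete}
Let $\mathcal C$ be a bounded subset of $C^\infty([0,1],\RR^2)$ and let $\eps>0$. There are $m$ and $\eta>0$ such that the following holds for small $\delta$. Let $\mu$ be a probability measure on $\mathcal C$, and let $f$ be a $\delta$-wave with
\[
\int\Big|\int_0^1f(t,\gamma(t))\,dt\Big|\,d\mu(\gamma)\ge\delta^\eta.
\]
\begin{enumerate}[(a)]
\item There is a ribbon of degree $m$, length at least $\delta^\eps$, thickness $\delta$ and width $\theta\in[\delta^3,1]$, such that the curves running along it have measure at least $\delta^{1+\eps}\theta$.
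\item Suppose $\mathcal C$ is a compact part of an algebraic family. Then there are $\theta\in[\delta^3,1]$, a curve $(x_1,y_1)\in\mathcal C$ and a polynomial $Q(t,x,y)$, such that the curves with
\[
\Vert x-x_1\Vert_\infty\le\theta\qquad\text{and}\qquad\Vert Q(t,\gamma)\Vert_\infty<\delta^{1-\eps}\Vert\partial_yQ(t,\gamma)\Vert_\infty
\]
have measure at least $\delta^{1+\eps}\theta$. The degree of $Q$ is bounded in terms of the family alone.
\end{enumerate}
\end{theorem}

\subsection{Two counting lemmas}
The Kakeya maximal estimate \cite[Corollary 9.1]{Ope26} states that, in every dimension $D$, the maximal average over unit tubes of radius $\delta$ maps $L^D(\RR^D)$ to $L^D(S^{D-1})$ with norm $O_\eps(\delta^{-\eps})$. We combine it with Nadjimzadah's lifting of polynomial curves to lines \cite{Nad26}, as is also done in \cite{HJ26}.

\begin{lemma}\label{extension}
Let $E\subset\RR^D$ be a union of unit cubes. Consider all polynomial maps $G\colon[0,1]^l\to B(0,R)$ of degree at most $k$ with $|G^{-1}(E)|\ge\lambda$. The union of their images meets $\lesssim_\eps R^\eps\lambda^{-C}|E|$ unit cubes, where $C=C(D,l,k)$.
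\end{lemma}

\begin{proof}
By polar coordinates, each image point is $g(0)$ for a polynomial curve $g\colon[0,1]\to B(0,R)$ that lies in $E$ on a subset of $[c\lambda^C,1]$ of measure $\gtrsim\lambda^C$. Write $\tau^kg(1/\tau)=\sum c_j\tau^j$, so $c_k=g(0)$. Put $r_0=0$ and $r_k=c_k$, and let $r_1,\dots,r_{k-1}\in B(0,R)$ be arbitrary. The line in $\RR^{1+kD}$ with components
\[
\ell_j(\tau)=c_{j-1}-r_{j-1}+\tau r_j,\qquad1\le j\le k,
\]
satisfies $\sum_j\tau^{j-1-k}\ell_j(\tau)=g(1/\tau)$. So a fraction $\gtrsim\lambda^C$ of the unit neighbourhood of this line, over $1\le\tau\lesssim\lambda^{-C}$, lies in a fixed set of volume $\lesssim\lambda^{-C}R^{(k-1)D}|E|$. The slopes of these lines fill the product of $B(0,R)^{k-1}$ and the set of image points. Rescale by $1/R$ and apply the Kakeya maximal estimate.
\end{proof}

\begin{lemma}\label{planar}
Let $g\colon[0,1]\times\RR\to\CC$ satisfy $|g|\le1$, and let each $g(t,\cdot)$ have Fourier support in $|\zeta|\sim1$. Let $\mathcal P$ be a $1$-separated set of polynomials of degree at most $m$ and size at most $R$, with $|\int_0^1g(t,p(t))\,dt|\ge\eta\ge1/R$ for each $p\in\mathcal P$. Let $E$ be the union of the vertical unit neighbourhoods of their graphs. Then
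\[
\#\mathcal P\lesssim_\eps R^\eps\eta^{-C}\min(\Vert g\Vert_1,|E|).
\]
\end{lemma}

\begin{proof}
Assume $m\ge2$. For $w\in\RR^{m+1}$ let $Ag(w)=\int g(t,\sum_jw_jt^j)\chi(t,w)\,dt$, with $\chi$ a smooth cutoff. By \cite[Theorem 2.1]{CCG26},
\[
\Vert A\Pi_jg\Vert_p\lesssim_\eps2^{-(m/p-\eps)j}\Vert g\Vert_p,\qquad p=m(m+1).
\]
Apply this to $g_R(t,y)=g(t,Ry)$ and sum over $2^j\gtrsim R$. We get $\Vert Ag_R\Vert_p^p\lesssim R^{-m-1+\eps}\Vert g\Vert_1$. Since $Ag_R$ is $O(R)$-Lipschitz, the first bound follows.

For the second bound we \emph{localize} $g$ to $E$. That is, we multiply it by the indicator of the vertical $R^\eps$-neighbourhood of $E$, and then apply a smooth vertical Fourier cutoff. This changes $g$ negligibly on $E$.
\end{proof}

\subsection{Reductions}
Suppose Theorem \ref{discrete} fails for some $\eps=\eps_0$. Take a sequence of counterexamples with $\delta\to0$, $\eta\to0$ and $m\to\infty$. We pass to subsequences freely, and write $A\lessapprox B$ for $A\le\delta^{-o(1)}B$. A function \emph{correlates} on an interval if its average along the curve over that interval has modulus $\gtrapprox1$.

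Restrict to a suitable time interval of length $\delta^{\eps_1}$, where $\eps_1\ll\eps_0$, and rescale it to $[0,1]$. Replace the curves by Taylor polynomials of a fixed degree $k$, with error a high power of $\delta$. Finally add $\delta^2(\omega_0+\omega_1t)$ to $x$, where $\omega\in[0,1]^2$ is uniform and independent of the curve. We now have a random polynomial curve $\gamma$ of degree $k$ with bounded coefficients, and $f$ still correlates with probability $\gtrapprox1$.

Let $t\in[0,1]$ be uniform and independent of $\gamma$. Let $I_a$ be the dyadic interval of length $\sim\delta^a$ that contains $t$. An event is \emph{substantial} if its probability is $\gtrapprox1$. If an average has modulus at least $\eta$, then the averages over a fraction $\eta/2$ of the subintervals have modulus at least $\eta/2$. Applying this to a slowly growing set of scales, we get a substantial event $\Omega$ on which
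\begin{equation}\label{allLevels}
f\text{ correlates on }I_a\text{ for every rational }a\in[0,3].
\end{equation}
To \emph{refine} is to replace $\Omega$ by a substantial subset. We do this freely.

We count using the coarse dimension formalism of \cite{Hru13}. A \emph{variable} is a random variable with $\delta^{-O(1)}$ values. Given countably many variables, we can refine so that each of them satisfies
\[
\mathbb P(Z=\zeta)=\delta^{h(Z)+o(1)}
\]
uniformly over the values $\zeta$ that $Z$ takes on $\Omega$. On every refinement, $Z$ then takes $\delta^{-h(Z)+o(1)}$ values, and $h(Z)$ is the limit of its Shannon entropy divided by $\log(1/\delta)$. So $h$ obeys Shannon's inequalities and is unchanged by refining.

Put $h(Z|Z')=h(Z,Z')-h(Z')$. Each value of $Z'$ occurs with $\lessapprox\delta^{-h(Z|Z')}$ values of $Z$, and we may discard the values that occur with far fewer. We say that $Z'$ \emph{determines} $Z$ if $h(Z|Z')=0$. We use the following variables.
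\begin{itemize}
\item $\bar q$ is $(t,x(t))$ rounded to accuracy $\delta^{10}$. The variable $q$ consists of $\bar q$ and $y(t)$ rounded to accuracy $\delta$. Thus $h(q)\le21$.
\item A \emph{label at level $a$} is a variable that includes $I_a$ and is a function of $(\gamma,I_a)$. Given a label, $t$ is uniform on $I_a$ and independent of $\gamma$.
\item The \emph{cap} $X_{a,b}$ is the label at level $a$ that records $x|_{I_a}$ to accuracy $\delta^b$. Its \emph{box} $\square_{a,b}$ is the region of width $\sim\delta^b$ over $I_a$ around the rounded graph.
\end{itemize}
We have $h(\bar q|X_{a,b})\le20-a-b$. Given $\bar q$, the cap $X_{a,b}$ is equivalent to the derivatives $x^{(j)}(t)$, $1\le j\le k$, at accuracy $\delta^{b-ja}$. Entropies are Lipschitz in such exponents, so their values at rational exponents fix them at all exponents.

\subsection{Broad labels}
``Bounded degree'' will mean bounded independently of $\delta$.

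\begin{lemma}\label{interp}
Let $Z$ be a variable that includes $I_a$. Let $T(t,x)$ be a polynomial of bounded degree that is a function of $Z$. Suppose that on $\Omega$ we have $|T|\le1$ along the curve over $I_a$. If $h(X_{a,b}|Z)>0$, then $|T|\lessapprox1$ on $\square_{a,b}$.
\end{lemma}

\begin{proof}
Let $b_0<b$ be maximal with $h(X_{a,b_0}|Z)=0$. Each value of $(Z,X_{a,b_0})$ occurs with arbitrarily many curves whose horizontal parts are $\gtrapprox\delta^{b_0}$-separated on $I_a$. Their values are separated at most times. Lagrange interpolation in $x$ and Remez's inequality in $t$ bound $T$ on $\square_{a,b_0}$.
\end{proof}

A label $B$ at level $a$ is \emph{broad at $(a,b)$} if it includes $X_{a,b}$, and $h(X_{a,b'}|\bar q,B)>0$ for all $b'>b$. Here $b\le3$. Whenever $h(X_{a,b'}|\bar q,B)>0$, we can make $B$ broad by adjoining $X_{a,b}$, where $b<b'$ is the last exponent at which this entropy vanishes.

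\begin{lemma}\label{filling}
Let $B$ be broad at $(a,b)$.
\begin{enumerate}[(i)]
\item The curves fill their box: $h(\bar q|B)=20-a-b$.
\item Let $g_B(t,x)$ be bounded functions with $x$-frequency $\delta^{-b'+o(1)}$, where $b<b'\le10$. Then $g_B$ does not correlate on $I_a$ on any refinement.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d(b')$ be the entropy of $x(t)$ at accuracy $\delta^{b'}$, given $B$ and the rounded time. This function is $1$-Lipschitz, and $d(b)=0$. Since $t$ is independent of $\gamma$ given $B$,
\begin{equation}\label{surplus}
h(X_{a,b'}|B)\ge d(b')+h(X_{a,b'}|\bar q,B)>d(b'),\qquad b<b'\le10.
\end{equation}
Suppose (i) fails. Then $d(10)-d(b_1)<10-b_1$ for some $b_1>b$. Let $E$ be the union of the squares $\bar q$ that occur with $B$. Its density in each $x$-interval of length $\delta^{b_1}$ is at most a fixed power of $\delta$. But the curves spend a fraction $\gtrapprox1$ of $I_a$ in $E$.

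Hence some Littlewood--Paley piece $g$ of a smooth majorant of $1_E$ correlates, with $x$-frequency $\delta^{-b'+o(1)}$ and $b_1\le b'\le10$. We have $\Vert g\Vert_1\lesssim|E|\lessapprox\delta^{a+b'-d(b')}$. Lemma \ref{planar} gives $h(X_{a,b'}|B)\le d(b')$, contrary to \eqref{surplus}.

Thus $d(b')=b'-b$. If (ii) failed, the second bound in Lemma \ref{planar} would contradict \eqref{surplus} in the same way.
\end{proof}

\section{Leaves and sheets}\label{leafSection}
A \emph{leaf at level $a$} is a label $P$ at level $a$ whose values are polynomials of bounded degree, such that $|y-P(t,x)|\lessapprox\delta$ along the curve over $I_a$. Suppose $(P,X_{a,b})$ is broad at $(a,b)$. Then $|P|\lessapprox1$ on $\square_{a,b}$ by Lemma \ref{interp}, so $(\bar q,P)$ determines $q$.

\subsection{Broad leaves are essentially disjoint}

\begin{lemma}\label{disjoint}
Let $P$ be a leaf at a rational level $a$, and let $B=(P,X_{a,b})$ be broad at $(a,b)$. Let $a<a'\le3$, let $X'=X_{a',b}$, and let $P'$ be $P$ rounded to accuracy $\delta$ on $\square_{a',b}$. Then $h(P'|q,X')=0$.
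\end{lemma}

\begin{proof}
Add to $P$ the polynomial $y(t)-P(t,x(t))$, rounded to a suitable accuracy $\delta^{1+o(1)}$. This changes no entropy, and by \eqref{allLevels} it makes $f(t,x,P(t,x))$ correlate on $I_a$. This function is $\delta^{-5}$-Lipschitz in $x$ near the box. By Lemma \ref{filling}(ii), the correlation comes from $x$-frequencies $\lessapprox\delta^{-b}$.

Consequently, for a fraction $\gtrapprox1$ of the times $t\in I_a$, the function $f(\cdot,\cdot,P)$ has average $\gtrapprox1$ against a weight on the part of the box over $[t,t+\delta^{a'}]$. The derivatives of the weight are $\lessapprox1$ in the coordinates of that part.

Let $x_0$ be the central curve of $X_{a,b}$, and fix $l>k(1+\deg P)$. Consider the short test curves
\[
\xi(t+\delta^{a'}\tau)=x_0(t+\delta^{a'}\tau)+\delta^b\sum_{j=0}^lc_j\tau^j,\qquad0\le\tau\le1,
\]
with $|c_0|\lessapprox1$ and $c_1,\dots,c_l\in[1,2]$. For each value of $B$, define two polynomial maps of $(t,c)$:
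\[
G_0=\big(t,\ \xi,\ P(t,\xi(t))\big),\qquad G_1=\big(t,\ \xi,\ P(\cdot,\xi(\cdot))\big).
\]
We record $t$ and the $\tau$-coefficients of $\xi$ to accuracy $\delta^{10}$, and the last entry to accuracy $\delta$. Put $M=\delta^{-l(10-b)}$ and $M_0=M\delta^{-h(q,X')}$.

By Lemma \ref{filling}(i), $G_0$ maps a fraction $\gtrapprox1$ of its domain into the $\lessapprox M_0$ cubes that are compatible with a value of $(q,X')$. By Lemma \ref{extension}, the images of all the maps $G_0$ together meet $\lessapprox M_0$ cubes. This remains true if the domains are dilated by a constant.

Foliate the box by varying $c_0$, and expand the weight in a Fourier series in $\tau$. For a fraction $\gtrapprox1$ of the pairs $(t,c)$, the function $e(j\tau)f$ then correlates with the lifted test curve $(\xi,P(\cdot,\xi))$ for some integer $|j|\lessapprox1$. Apply the second bound of Lemma \ref{planar} in the vertical cylinder over each $(t,\xi)$, and sum. Every point of a lifted test curve gives a value of $G_0$, after re-expanding $\xi$ at that time, and re-expansion preserves volume. Hence the correlating pairs have $G_1$-images in $\lessapprox M_0$ cubes. By Lemma \ref{extension}, so do all pairs.

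By the choice of $l$, a cube in the image of $G_1$ determines $(P',X')$. Each value of $(P',X')$ accounts for $\gtrapprox M\delta^{-(20-a'-b)}$ cubes. Therefore
\[
h(P',X')\le h(q,X')-(20-a'-b).
\]
Since $h(q|P',X')\le20-a'-b$, the lemma follows.
\end{proof}

\subsection{Broad leaves have bounded algebraic degree}
The next lemma is a quantitative version of the vanishing argument used to bound the degree of Fano varieties \cite{Nad91}. Its point is that $k_0$ does not depend on the degree of the leaf.

\begin{lemma}\label{algebraic}
Let $P$ be a leaf, and let $B=(P,X_{a,b})$ be broad at $(a,b)$. There is a polynomial $Q_B(t,x,y)$ of degree at most $k_0=k_0(k)$, with coefficients of size $\delta^{-O(k_0)}$, such that
\[
\sup_{I_a}|Q_B(t,\gamma)|\lessapprox\delta\qquad\text{and}\qquad\sup_{I_a}|\partial_yQ_B(t,\gamma)|\gtrapprox1.
\]
\end{lemma}

\begin{proof}
Let $\Vert Q\Vert$ be the supremum of $|Q|$ over $\{(t,x)\in\square_{a,b},\ |y-P|\le\delta\}$. Choose $k_0$ with $\binom{k_0+3}3>\binom{kk_0+2}2$. For each $(B,\bar q)$ there is $Q$ of degree at most $k_0$ with $\Vert Q\Vert=1$, such that $T=Q(t,x,P(t,x))$ vanishes to order greater than $kk_0$ at $\bar q$.

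Put $\vartheta=\delta+\Vert\delta\partial_yQ\Vert$. Along a curve with this value of $(B,\bar q)$ we have $|Q-T|\lessapprox\vartheta$. So the derivatives of $Q(t,\gamma)$ of order at most $kk_0$ at the time of $\bar q$, normalized to $I_a$, are $\lessapprox\vartheta$. Since $Q(t,\gamma)$ has degree at most $kk_0$, it is $\lessapprox\vartheta$ on $I_a$, and so is $T$. Lemma \ref{interp} gives $1=\Vert Q\Vert\lessapprox\vartheta$.

Keep one such $Q$ for each $B$. Let $j\ge1$ be maximal such that $\delta^j\partial_y^jQ(t,x,P)$ has supremum $\gtrapprox1$ on the box. By Lemma \ref{interp}, its supremum along the curve is also $\gtrapprox1$. Take $Q_B=\delta^j\partial_y^{j-1}Q$.
\end{proof}

We will use Biernacki's theorem \cite{Bie36}; see also \cite{RY97}. If $g$ is holomorphic in $|\zeta|<2$ and is either constant or at most $p$-to-one, then
\begin{equation}\label{biernacki}
\max_{|\zeta|\le1}|g|\lesssim_p\max_{j\le p}|g^{(j)}(0)|.
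\end{equation}
It applies to holomorphic branches of algebraic functions of bounded degree. It gives them the Bernstein and Remez inequalities of a polynomial of bounded degree.

\subsection{The boundary curve}
Call a rational pair $(a,b)\in[0,3]^2$ \emph{admissible} if there is a leaf $P$ at level $a$ with $h(X_{a,b}|\bar q,P)>0$. Go through the rational pairs in turn, refine whenever this makes the pair admissible, and diagonalize. After this, no further refinement creates a new admissible pair.

Let $\mathcal A$ be the closure of the set of $(a',b')$ with $a'\ge a$ and $b'\ge b$ for some admissible $(a,b)$. By Lemma \ref{disjoint}, at each interior point $(a,b)$ of $\mathcal A\cap[0,3]^2$ there is a leaf $P$ at level $a$ with
\begin{equation}\label{zeroCost}
h(P|q,X_{a,b})=0,\qquad h(q|\bar q,P)=0.
\end{equation}
Taking $P$ to be the rounded polynomial $y(\cdot)$ and using the perturbation $\omega$, we see that $(0,2)\in\mathcal A$.

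Let $u^*=\min\{b\colon(0,b)\in\mathcal A\}$. Until Section \ref{classSection}, $u$ denotes a number in $[0,u^*]$. Define
\[
a(u)=\min\{a\colon(a,a+u)\in\mathcal A\},\quad b(u)=a(u)+u,\quad X(u)=X_{a(u),b(u)},\quad D(u)=h(X(u)|q).
\]
Then $a(u)$ is nonincreasing and $b(u)$ is nondecreasing. When $u$ increases by $r$, each exponent $b(u)-ja(u)$ increases by an amount between $r$ and $kr$. So the caps $X(u)$ are nested given $\bar q$. The function $D$ is Lipschitz and nondecreasing, and $D(0)=0$. We will show that $D$ vanishes identically.

\subsection{Sheets}
Now let $\eps$ tend to zero along a sequence, \emph{after} $\delta\to0$. Put $K=\delta^{-\eps}$, and write $\approx$ for equality up to $o(\eps)$. Levels are rounded to rationals, with error $o(\eps)$, whenever necessary. Constants $C$ depend only on $k$ and on the number $\sigma$ below.

\begin{lemma}\label{sheet}
Let $u=u(\eps)$ stay in a compact subset of $(0,u^*)$. Suppose that
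\begin{equation}\label{growth}
D(u+j\eps)-D(u+j'\eps)\ge\sigma(j-j')\eps-o(\eps)\quad\text{for all fixed }j>j',
\end{equation}
where $\sigma>0$. Then there is a label $S$ at level $a(u)-\eps$, whose values are polynomials in $(t,x)$ of bounded degree, with $h(S|q,X(u))\approx0$. Along the curve over $I_{a(u)-\eps}$, the function $\delta^{-1}(y-S)$ is within $K^{-1}$ of a polynomial of degree at most $C$ and size at most $K^C$.
\end{lemma}

We call $S$ a \emph{sheet}. It is longer than a leaf, but also thicker.

\begin{proof}
It suffices to obtain $|y-S|\le K^C\delta$. The bound on the degree then follows by using $2\eps$ in place of $\eps$ and taking a Taylor polynomial on the shorter interval.

By \eqref{zeroCost} and \eqref{growth}, there are $(a,b)\approx(a(u),b(u))$ and a leaf $P$ satisfying \eqref{zeroCost}, such that $R=(P,X_{a,b})$ is broad at $(a,b)$. By Lemma \ref{filling}(i),
\begin{equation}\label{countR}
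h(R)=h(q,R)-(20-a-b).
\end{equation}
Put $l=2k+4$ and $J=I_{a-l\eps}$. Choose a second time $t_0\in J$ independently. By Cauchy--Schwarz we may assume $(\gamma,t_0)\in\Omega$. Let $\bar q_0,R_0$ be the variables at time $t_0$, and let $Q$ be the polynomial that Lemma \ref{algebraic} attaches to $R_0$.

Add $\delta^{C}y^{k_0+1}$ to $Q$, with $C$ large, so that its roots in $y$ have size $\delta^{-O(1)}$. Along the curve, $|Q|\le K^C\delta$ on $J$, and $|\partial_yQ|\gtrapprox1$ on most of $J$. So we may assume that throughout $I_{a-\eps}$ some complex root is within $K^C\delta$ of $y$.

\medskip\noindent{\bf Step 1. The roots do not branch near the curve.}
Let $\Delta(t,x)$ be the discriminant in $y$ of the square-free part of $Q$. Write $\Delta(t,x(t)+\zeta)=\sum_j\Delta_j(t)\zeta^j$, and put $\varrho=K^{l-1/2}\delta^b$. Call the curve exceptional if
\[
\sup_J|\Delta_0|\le\max_{j\ge1}\varrho^j\sup_J|\Delta_j|.
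\]
For such a curve, $\Delta(t,\cdot)$ has a root within $O(\varrho)$ of $x(t)$ at most times in $J$. Curves through $\bar q_0$ that are $K^{-1/4}\delta^b$-separated on the interval of $R_0$ are $\gtrsim K^{l-1/4}\delta^b$-separated at most times in $J$. So given $(\bar q_0,R_0)$, the exceptional curves lie in boundedly many caps of width $K^{-1/4}\delta^b$. By broadness we may discard them.

For the other curves we may assume $|\Delta_0(t)|\gtrapprox\sup_J|\Delta_0|$. Then $\Delta\ne0$ on the complex tube
\[
|t'-t|\lesssim K^2\delta^a,\qquad|x'-x(t')|\lesssim K^{l-1}\delta^b.
\]
So the roots are holomorphic on this tube. Well inside it, they agree with Taylor polynomials of bounded degree up to $\delta^{10}$. One root $Y$ is within $K^C\delta$ of $y$ on a fixed fraction of $I_{a-\eps}$. By Remez's inequality this holds on all of $I_{a-\eps}$.

\medskip\noindent{\bf Step 2. The root is nearly determined by $(q,R)$.}
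Apply Lemma \ref{extension} on $J$ to the curves with a given value of $R_0$. It gives $h(q|R_0)\le20-a-b+C\eps$. Also $h(X_{a,b}|q,R_0)\le C\eps$. With \eqref{zeroCost} and \eqref{countR}, we get $h(R_0|q,R)\le C\eps$.

The variables $R_0$ and $\bar q$ determine the root $Y$. So \eqref{growth} gives $h(X_{a,b+C'\eps}|q,R,R_0,Y)>0$ for a suitable constant $C'$. By Lemma \ref{interp},
\[
|Y-P|\lessapprox K^C\delta\quad\text{on }\square_{a,b+C'\eps}.
\]
The same bound therefore holds on $\square_{a+C'\eps,b+C'\eps}$, and this box is determined by $(q,R)$.

Suppose two roots $Y,\tilde Y$ occur with the same $(q,R)$. They differ by $\lessapprox K^C\delta$ on this small box. Their difference is algebraic of degree $O_k(1)$. It is holomorphic on a common tube, since $l-1>2k+1$. Applying \eqref{biernacki} on complex lines gives $|Y-\tilde Y|\le K^{C''}\delta$ on $\square_{a-\eps,b-k\eps}$. This box is also determined by $(q,R)$.

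Let $S$ be a Taylor polynomial of $\operatorname{Re}Y$ on the last box, rounded to accuracy $K^{C''}\delta$. Then $(q,R)$ determines $S$. Finally, for each $(\gamma,I_{a-\eps})$ fix a value of $t_0$ for which all of the above holds on a substantial event. This makes $S$ a label.
\end{proof}

\section{Proof of Theorem \ref{mainThm}}\label{mainSection}

\subsection{The function $D$ vanishes}
Suppose $D(u^*)>0$. Then for some $\sigma>0$, we have $D'\ge\sigma$ on a set $U\subset(0,u^*)$ of positive measure. We will find an admissible pair beyond the boundary curve.

\medskip\noindent{\bf Step 1. The leaves lengthen along the boundary curve.}
Let $u\in U$ and $(a,b)=(a(u),b(u))$. Take the sheet $S$ from Lemma \ref{sheet}, and add to it $y-S$ along the curve, rounded to accuracy $\delta$. This is a leaf $P$ at level $a-\eps$ with $h(P|q,X(u))\le C\eps$. By \eqref{growth}, $h(X_{a-\eps,b+C'\eps}|\bar q,P)>0$. So $a(u+(C'+1)\eps)\le a-\eps+o(\eps)$.

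After decreasing $\sigma$ and applying Egorov's theorem, we may assume that $U$ is compact, that $D$ and $a(\cdot)$ are uniformly differentiable on $U$, and that the derivative of $a(\cdot)$ is at most $-\sigma$ there.

\medskip\noindent{\bf Step 2. The choice of $u$.}
Put $\rho=\eps^{1/2}$ and $\lambda=\eps^{9/10}$. Let $q^-$ consist of $\bar q$ and $y(t)$ rounded to accuracy $\delta^{1-\lambda}$. For $u\in U$, let $u_1$ be the multiple of $\rho$ in $[u+\rho,u+2\rho)$, and let $X^+=X(u_1+5k\rho)$.

By \eqref{zeroCost} there is a leaf $P_1$, at a level $\approx a(u_1)$, that is determined by $(q,X(u_1+\rho))$. Let $x^+$ be a polynomial in the cap $X^+$ that passes through $\bar q$, chosen as a function of $(\bar q,X^+)$. Let $Z_{a'}$ be the restriction of $P_1(\cdot,x^+(\cdot))$ to $I_{a'}$, taken modulo constants and rounded to accuracy $\delta$.

The functions $u'\mapsto h(q|q^-,X(u'))$ and $a'\mapsto h(Z_{a'}|q^-,X^+)$ are monotone, with values in $[0,\lambda]$. The second depends on $u$ only through $u_1$. Since $\lambda\rho$ and $\lambda^2/\rho$ are $o(\eps)$, averaging over $U$ and using Step 1 gives $u\in U$ with
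\begin{align}
h(q|q^-,X(u-\rho))&\approx h(q|q^-,X^+),\label{gen1}\\
h(Z_{a(u)-\lambda}|q^-,X^+,Z_{a(u)+\lambda})&\approx0.\label{gen2}
\end{align}

Next let $D^*(u')=h(X_{a(u')-\eps,b(u')-\eps}|q)$. Since $|D^*-D|\le C\eps$, we can move $u$ by $O(\eps)$ to arrange that
\begin{equation}\label{gen3}
D^*(u+\eps/(2k))-D^*(u)\ge\eps/C.
\end{equation}
We keep the variables in \eqref{gen1} and \eqref{gen2}; they have room for such a move. From now on $(a,b)=(a(u),b(u))$. Condition \eqref{growth} holds at every point $u+O(\eps)$.

\medskip\noindent{\bf Step 3. The shape of the curve is independent of its height.}
Let $S$ be a sheet at a point $u+O(\eps)$, with a fixed multiple of $\eps$ in place of $\eps$. Let $a_S$ be its level. Let $\dot r$ be $\delta^{-1}(y-S)$ along the curve over $I_{a_S}$, taken modulo constants and rounded to unit accuracy. Let $B$ be a variable that includes $S$ and a cap $X=X_{a+O(\eps),b+O(\eps)}$, with $h(B|q,X)\approx0$. We claim that
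\begin{equation}\label{indep}
h(q|\bar q,B,X^+,\dot r)\approx h(q|\bar q,B).
\end{equation}

Given $\bar q$, the cap $X_{a_S,b+5k\rho}$ determines $X(u_1+2\rho)$. Since $D$ increases, this cap has positive entropy given $(q,P_1,S)$. By Lemma \ref{interp}, $|P_1-S|\le K^{O(1)}\delta$ on its box. In particular, $(\bar q,S)$ determines $q^-$.

The curves $x$ and $x^+$ differ by at most $\delta^{\rho/2}$ times the width of this box. Hence, up to an error $\lessapprox\delta$,
\[
y-S(t,x)=P_1(t,x^+)-S(t,x^+)\quad\text{over }I_{a_S}.
\]
The left side has oscillation $O(\delta)$ on $I_{a+\lambda/2}$. So $(\bar q,X^+,S)$ determines the conditioning variables in \eqref{gen2}, and therefore $h(\dot r|\bar q,X^+,S)\approx0$.

Given $\bar q$, the cap $X$ lies between $X(u-\rho)$ and $X^+$. By \eqref{gen1}, the mutual information of $q$ and $X^+$ given $(q^-,X)$ is $o(\eps)$. Since $h(B|q,X)\approx0$, this remains true given $(q^-,B)$. This proves \eqref{indep}. It follows that, for any variable $V$ determined by $(\bar q,X^+)$,
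\begin{equation}\label{indep2}
h(V|\bar q,B)\approx h(V|q,B)\approx h(V|q,X).
\end{equation}

\medskip\noindent{\bf Step 4. There are many directions.}
Let $S$ be the sheet at $u$. For $j\ge0$ put $B_j=(S,X_{a-\eps,b-\eps+j\eps})$. Pass to a subsequence along which the normalized entropies below converge, and let
\[
\phi(j)=\lim\eps^{-1}h(B_j|\bar q,B_0).
\]
By \eqref{gen3} and \eqref{indep2}, $\phi(1/2)\ge1/C$. Since $\phi$ is Lipschitz, we can fix $j_0\in(0,1/2)$ with $\phi'(j_0)\ge1/C$. For small $j\ge0$, it follows that
\begin{equation}\label{manyBroad}
B_{j^*}\text{ is broad for some }j^*\text{ with }j_0+j\le j^*\le j_0+j+o(j)+o(1).
\end{equation}
Here $o(1)$ refers to $\eps\to0$. Let $V_j$ be $x'(t)$ rounded to accuracy $\delta^{u+(j_0+j)\eps}$, and put $\psi(j)=\lim\eps^{-1}h(V_j|\bar q,B_{j_0})$. We claim that
\begin{equation}\label{directions}
\psi(j)\ge\sigma'j\quad\text{for all small }j,\qquad\sigma'=1/C.
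\end{equation}

To prove this, condition on $B_{j_0}$ and normalize its box to unit size. Let $[\cdot]_i$ denote rounding to accuracy $K^{-ij}$. Let $J$ be the dyadic interval of length $\sim K^{-j}$ that contains $t$. Define
\[
m_i=\lim\eps^{-1}h\big([x|_J]_i\ \big|\ t,[x(t)]_i\big),
\]
with times rounded as in $\bar q$. Then $m_1=0$. Also $m_{k+1}\ge\phi(j_0+j)-\phi(j_0)$, because $[x|_J]_{k+1}$ determines $[x]_1$.

By \eqref{manyBroad} and Lemma \ref{filling}(i), the fine position $\bar q$ carries normalized information $o(j)$ about $[x]_i$,  given $(t,[x(t)]_i)$. So the normalized entropy of $[x'(t)]_i$ given $(t,[x(t)]_i)$ is at most $\psi(ij)+o(j)$.

Choose independent times $t_1,\dots,t_k\in J$. By H\"older's inequality we may assume that each $(\gamma,t_l)\in\Omega$. These times and $[x|_J]_i$ determine each $[x(t_l)]_i$. The values $[x'(t_l)]_i$ determine $[x'|_J]_i$. Together with $[x(t)]_{i+1}$, this determines $[x|_J]_{i+1}$. Hence
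\[
m_{i+1}\le m_i+k\psi(ij)+o(j).
\]
Summing gives $k^2\psi(kj)\ge j/C-o(j)$, which proves \eqref{directions}.

\medskip\noindent{\bf Step 5. Reduction to lines in a short window.}
We will choose a large constant $A=A(k,\sigma)$, and then a fixed $\eta>0$ with $A\eta$ small. Put
\[
N=K^\eta,\qquad u_2=u+j_0\eps,\qquad a'=a(u_2)-\eta\eps,\qquad b'=b(u_2)-\eta\eps.
\]
Let $S'$ be the sheet at $u_2$, with $\eta\eps$ in place of $\eps$. Then $B=(B_{j_0},S',X_{a',b'})$ is a label at level $a'$. Given $\bar q$, the cap in $B_{j_0}$ determines $X(u)$, $X(u_2)$ and $X_{a',b'}$. So Step 3 applies to $B$ and $S'$. By \eqref{indep2} and \eqref{directions},
\begin{equation}\label{directions2}
h(V_j|q,B)\approx h(V_j|\bar q,B)\approx h(V_j|\bar q,B_{j_0})\ge\sigma'j\eps-o(\eps),\qquad0\le j\le A\eta.
\end{equation}

Fix a value of $B$. Subtract the central curve of $B_{j_0}$ and a constant from $x$, and normalize $\square_{a',b'}$ to unit size. The interval $I_{a'}$ is shorter than $I_{a-\eps}$ by a factor of at least $K^{1/3}$. So $x$ is within $O(N^{-A})$ of a line $L=(s,c)$ in an $N^{-A}$-grid. We claim that
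\begin{equation}\label{parallel}
h(c|s,B)\approx A\eta\eps.
\end{equation}
In other words, each slope occurs with nearly all intercepts.

By \eqref{directions2}, $B$ becomes broad after increasing $b'$ by $o(\eps)$. So $h(\bar q|B)\approx20-a'-b'$. Next take a broad $B_{j^*}$ with $j_0+A\eta\le j^*\le j_0+3A\eta$. Together with $I_{a'}$, it determines $s$. Its curves fill its box, which is wider than $\square_{a',b'}$. Hence $s$ and $\bar q$ have no mutual information given $(B_{j_0},X_{a',b'})$. By \eqref{directions2},
\[
h(s|B)\le h(s|B_{j_0},X_{a',b'})=h(s|\bar q,B_{j_0})\approx h(s|\bar q,B).
\]
Thus $h(\bar q|s,B)\approx20-a'-b'$, and \eqref{parallel} follows.

Put $\alpha=h(q|\bar q,B)$. By Lemma \ref{extension}, the curves with label $B$ meet $\lessapprox\delta^{-h(q|B)}$ of the cells $q$ over the whole of $I_{a'}$. Localize $f$ to a $\delta^{-o(1)}$-fold enlargement of these cells, as in Lemma \ref{planar}, and cut it off to a dilate of the box. Write the result as $F$, using the vertical coordinate $\delta^{-1}(y-S')$. Then $\Vert F\Vert_1\lessapprox\delta^{-\alpha}$. In this coordinate, the curve has height within $O(N^{-1})$ of a rounded polynomial $r$ of degree $m\le C$ and size $N^C$.

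Adjoining $r$ to $B$ costs entropy at most $C\eta\eps$. By \eqref{directions2}, the resulting label becomes broad after increasing $b'$ by at most $C'\eta\eps$. By Lemma \ref{filling}(ii), the $x$-frequencies of $F$ above $N^{C'+1}$ do not correlate. (Frequencies much higher than $\delta^{-10}$ in the original coordinates are negligible along the curve.) Let $G$ be $F$ with those frequencies removed, and take $A>C+C'+3$. Then
\begin{equation}\label{model}
\Vert G\Vert_2^2\lesssim\Vert G\Vert_1\lessapprox\delta^{-\alpha},\qquad\Big|\int_0^1G(t,c+st,r(t))\,dt\Big|\gtrapprox1,
\end{equation}
and $G$ has vertical frequency $\sim1$. The second inequality holds for all lines in the grid square of $L$.

\medskip\noindent{\bf Step 6. A larger leaf.}
Let $p=r-r(0)$, rounded to an accuracy $\delta^{o(1)}$ that preserves \eqref{model}. Call $(L,p)$ the \emph{class} of the curve. By \eqref{indep},
\[
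h(r(0)|B,L,p)\ge\alpha-o(\eps),
\]
where $r(0)$ is rounded to unit accuracy. Lemma \ref{planar}, applied in the vertical planes over lines of slope $s$, gives $h(c,p,r(0)|s,B)\le A\eta\eps+\alpha$. With \eqref{parallel}, this shows that each line carries at most $K^{o(1)}$ classes. Moreover, each class satisfies
\[
\int\Big|\int_0^1G(t,c+st,y_0+p(t))\,dt\Big|^2dy_0\ge K^{-o(1)}\Vert G\Vert_2^2.
\]

Let $\nu$ be the uniform measure on the slopes that occur with $B$. By \eqref{directions2}, $\nu(J)\le K^{o(1)}|J|^{\sigma'}$ for $|J|\ge N^{-A}$. Fix a small $\kappa$, take $\kappa_0$ from Proposition \ref{inverse}, and then fix $\eps$ small.

Let $\LL$ be any set of lines of measure at least $N^{-\kappa_0/2}$, with one class chosen on each line. Integrate the last display over $\LL$, and apply Plancherel's theorem in $y_0$. We find $|\zeta|\sim1$ for which the normalized function $\widehat G(\cdot,\cdot,\zeta)$ satisfies \eqref{inverseHyp} with phases $-\zeta p$. So there is a polynomial $T(t,x)$ such that $p-T|_L$ has oscillation $O(N^\kappa)$ on a set of classes of measure at least $N^{-\kappa}$. By Remez's inequality we may take $T$ of size at most $N^{C+1}$.

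Remove these classes and repeat. After at most $N^\kappa K^{o(1)}$ steps, the remaining lines have measure less than $N^{-\kappa_0/2}$. By \eqref{parallel} we may discard them. So $T$ is a label with $h(T|B)\le2\kappa\eta\eps$.

Add $\delta T$ to $S'$, and then add the remaining difference along the curve, rounded to accuracy $\delta$. Apart from its constant term, this difference has size $O(N^\kappa\delta)$ and degree at most $C$. We obtain a leaf $P$ at level $a'$ with
\[
h(P|q,B)\le C\kappa\eta\eps.
\]
If $\kappa$ is small enough, \eqref{directions2} gives $h(V_{\eta/2}|q,B,P)>0$. Hence
\[
h(X_{a',b'+\eta\eps/2}|\bar q,P)>0.
\]
So there is an admissible pair with both coordinates strictly smaller than those of $(a(u_2),b(u_2))$. This contradicts the definition of $a(u_2)$. We conclude that $D(u^*)=0$.

\subsection{From the vanishing of $D$ to Theorems \ref{discrete} and \ref{mainThm}}

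\begin{proof}[Proof of Theorem \ref{discrete}]
Let $a>0$ be small, and let $P$ satisfy \eqref{zeroCost} at $(a,u^*+a)$. Since $D(u^*)=0$, we have $h(P,X_{a,u^*+a}|q)=O_k(a)$. Increase the second exponent to the value $b$ at which $B=(P,X_{a,b})$ becomes broad. The perturbation $\omega$ ensures $b\le2+a$, and we still have $h(B|q)=O_k(a)$. By Lemma \ref{filling}(i),
\[
h(B)=h(q)+h(B|q)-h(q|B)\le21+O_k(a)-(20-a-b)=1+b+O_k(a).
\]
So a set of curves of probability at least $\delta^{1+b+O_k(a)}$ runs along one ribbon of bounded degree, width $O(\delta^b)$ and thickness $\lessapprox\delta$.

Cut this ribbon into ribbons of thickness $\delta/2$, and keep the most popular. Fix a value of $\omega$ by averaging, and undo the perturbation, the Taylor approximation and the rescaling. For small $a$ this gives (a) with $\eps=\eps_0$, which is a contradiction.

For (b), suppose the original curves lie on algebraic curves of degree at most $k_1$. They extend holomorphically to a fixed neighbourhood of $[0,1]$. By B\'ezout's theorem, a polynomial of degree $k_0$ is constant or at most $k_1k_0$-to-one on each of them. So the proof of Lemma \ref{algebraic} applies to $B$ with $k_1$ in place of $k$, using \eqref{biernacki} in place of the bound on the degree. The Taylor error is negligible, because the coefficients of $Q$ have size $\delta^{-O(k_0)}$.

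The Remez inequality for algebraic functions extends the bounds on $Q(t,\gamma)$ and $x-x_1$ to $[0,1]$. The loss is $\delta^{-C(\eps_1+a)}$, where $C$ depends only on the family. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainThm}]
Let $\delta=2^{-j}$ and let $|g|\le1$. Then $\Pi_jg(t,\cdot)$ is a bounded multiple of a sum of two functions. One is a $\delta$-wave, and the other is a $\delta$-wave with $x$ and $y$ interchanged. For $\eps=\alpha/2$ and small $\delta$, the conclusion of Theorem \ref{discrete}(a) contradicts \eqref{ribbonHyp}. So $|\int\!\int\Pi_jg\,d\mu_t\,dt|\lesssim\delta^\eta$, and the estimate follows by duality. Summing in $j$ shows that $\mu_t\in L^1$ for a.e.~$t$.
\end{proof}

\section{Proof of Theorem \ref{classification}}\label{classSection}
We use standard facts about semialgebraic and subanalytic sets \cite{DM96}: cell decomposition, definable choice, and uniform bounds on multiplicity and area in definable families. We also use Puiseux's theorem with parameters \cite{Paw84}. It says that near a generic value of the parameters, a bounded semialgebraic function of $\delta>0$ is analytic in the parameters and a root of $\delta$, up to $\delta=0$.

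\subsection{Part (A)}
Pass to the subfamily with the small cell $\Phi$, and write its free parameters as $u$. Recentering and shrinking, we may assume $|\det\partial_s(\pi_z\Phi)|\sim r^{\oz}$.

\medskip\noindent{\bf Step 1. Collapsing a cell at a given time.}
We modify the $u$-component of $\Phi$ to get small cells $\Psi_{t_0}$, analytic in $t_0$ on an interval $I'$, such that
\begin{equation}\label{collapse}
\text{the minors of }\partial_s[\gamma(t,\Psi_{t_0})]\text{ are }O\big(r^{\oz}(r+|t-t_0|)\big).
\end{equation}
If $\og>\oz$, take $\Psi_{t_0}=\Phi$. Otherwise $\og=\oz$, and we may assume $\partial_{u_1}\gamma\ne0$ after shrinking. Add $r^\alpha\sigma$ to the $u_1$-component of $\Phi$. Let $\omega_t$ be the resulting two-form $d\gamma_1\wedge d\gamma_2$ in the variables $(s,\sigma)$.

For large $\alpha$ we have $\omega_t=O(r^{\oz})$. For $\alpha=0$ this fails. Indeed, $\partial_{s_i}\gamma=O(r)$ and any three planar vectors are dependent, so
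\[
|\partial_{s_i}\gamma\wedge\partial_{s_j}\gamma|\lesssim r\max_l|\partial_{u_1}\gamma\wedge\partial_{s_l}\gamma|.
\]
Expand in powers of $r$ and $\sigma$. The least $\alpha$ with $\omega_t=O(r^{\oz})$ is then positive and rational. Replacing $r$ by a power, assume it is an integer.

By minimality, the limit $\omega_t^0$ of $r^{-\oz}\omega_t$ involves $\sigma$ or $d\sigma$. It is closed, so it involves $d\sigma$. It is also decomposable. Near a generic point we can therefore write $\omega^0_{t_0}=d\chi\wedge d\chi'$ with $\partial_\sigma\chi\ne0$, analytically in $(t_0,w)$. Solve $\chi=\text{const}$ for $\sigma$ as a function of $s$. The form $\omega^0_{t_0}$ vanishes on this graph, so the resulting cell satisfies \eqref{collapse}.

Let $s$ range over a small closed cube. The set of values of $\gamma(t,\Psi_{t_0})$ has a definable section of bounded area in this cube. By \eqref{collapse}, that set has area $O(r^{\oz}(r+|t-t_0|))$.

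\medskip\noindent{\bf Step 2. A Baire category argument.}
We follow K\"orner \cite{Kor03}. Let $Z_0\times U_0$ be a small closed box of parameters. Let $\mathcal M$ be the compact space of probability measures on it whose first marginal is normalized Lebesgue measure. For an interval $J\subset I'$ and $\eps>0$, let $\mathcal M(J,\eps)$ consist of the measures that give mass greater than $1-\eps$ to some open set $O$ with
\[
\Big|(J\times\RR^2)\cap\bigcup_{w\in O}\beta_w\Big|\le C_0|J|^2.
\]
This set is open. We claim that it is dense, for a constant $C_0$ independent of $J$ and $\eps$.

Measures on graphs of step functions are dense in $\mathcal M$. So consider an open set $V\subset Z_0$ and a constant $u$ in the interior of $U_0$, and fix $t_0\in J$. For fixed $s$, the map $z\mapsto\pi_z\Psi_{t_0}(r,(z,u),s)$ is $C^1$-close to the identity. Hence, for small $r$, each point well inside $V$ lies in the projected cell for a set of $z$ of measure $\sim r^{\oz}$. A random choice of $O(|V|r^{-\oz})$ such cells, projecting inside $V$, covers a fixed fraction of $V$.

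Repeat on the uncovered open set until less than a fraction $\eps$ remains. The cells used satisfy $\sum r_i^{\oz}\lesssim|V|$. By Step 1, their curves occupy volume $\lesssim|V||J|^2$ over $J$. Move the measure into these cells, keeping $z$ fixed, and let $O$ be a small neighbourhood of their union. The cells can be taken arbitrarily small, so this proves the claim.

Choose $\eps_J$ for the dyadic subintervals of $I'$ with $\sum\eps_J<1/2$. By Baire's theorem, some measure lies in every $\mathcal M(J,\eps_J)$. It gives positive mass to a compact subset of $\bigcap_JO_J$. This subset projects to a set of $z$ of positive measure. The union of its curves over $I'$ is compact and null. \qed

\subsection{Part (B)}
Among the connected semialgebraic subfamilies embedded in $W$ that admit Nikodym sets, choose one with the fewest free parameters, and rename it $\Gamma$. Suppose $d=0$. Then all $2\times2$ minors of $\partial_z\gamma$ vanish identically, since otherwise a change of variables and Fubini's theorem exclude Nikodym sets. So the small cell $z+rs$ has $\og=\infty$, and (B) and (C) hold.

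Assume now that $d\ge1$. By minimality, $\gamma$ depends on $u$. By minimality and cell decomposition, no semialgebraic subset of $W$ of lower dimension admits Nikodym sets. Let $\Sigma$ be the set of points all of whose neighbourhoods admit Nikodym sets. It follows that $\Sigma$ is not contained in a semialgebraic set of lower dimension.

For a semialgebraic set $Z\subset\RR^n$, let $V(Z)$ be the supremum of $\ell_1\cdots\ell_n$ over all subsets of $Z$ of the form
\begin{equation}\label{staircase}
\{z\colon0<z_i-g_i(z_1,\dots,z_{i-1})<\ell_i,\ 1\le i\le n\}.
\end{equation}
The existence of such a subset is a first-order condition, so $V$ is semialgebraic in parameters. Let $Z$ be bounded and of bounded complexity. Pigeonholing the lengths of its fibres, one coordinate at a time, gives
\[
|Z|\lesssim V(Z)\log^n(1/\delta)+\delta^{10}.
\]

For a closed ball $U\subset W$, consider the sets
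\[
B=\big\{w\in U\colon\Vert\gamma_1(\cdot,w)-\gamma_1(\cdot,w_1)\Vert_\infty\le\theta,\ \ \Vert Q(t,\gamma)\Vert_\infty<\delta\Vert\partial_yQ(t,\gamma)\Vert_\infty\big\},
\]
and the analogous sets with $x$ and $y$ interchanged. Here $w_1\in U$, $\theta\in[\delta^4,1]$, and $Q$ has the degree given by Theorem \ref{discrete}(b). Let $\Lambda_U(\delta)$ be the supremum of $V(\pi_zB)/(\theta\delta)$ over all such $B$. This is a semialgebraic function.

Let $U$ be centered at a point of $\Sigma$. Measurable selection gives a probability measure $\mu$ on $U$ whose $z$-marginal has bounded density, and whose curves all meet a fixed null set in positive length. So the conclusion of Theorem \ref{mainThm} fails for $\mu$. By Theorem \ref{discrete}(b), for each $\eps>0$ we have $\Lambda_U(\delta)\ge\delta^\eps$ for arbitrarily small $\delta$. A semialgebraic function has power asymptotics, so
\begin{equation}\label{liminf}
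\liminf_{\delta\to0}\Lambda_U(\delta)>0.
\end{equation}
The set of points $w_0$ such that \eqref{liminf} holds for every small ball $U=\overline{B(w_0,\varrho)}$ is semialgebraic. It contains $\Sigma$, so it contains an open set.

For $w_0$ in this open set, use definable choice to select $B$, a subset \eqref{staircase} of $\pi_zB$, and a section over that subset. We obtain a semialgebraic map $\Phi(\delta,w_0,\varrho,s)\in B$, for $s\in(0,1)^n$, with
\[
\det\partial_s(\pi_z\Phi)\ge c(w_0,\varrho)\,\theta\delta.
\]
Near generic $(w_0,\varrho,s)$, this map and the normalized data of $B$ are analytic in a root $r$ of $\delta$. Thus $\oz$ is at most the order of $\theta\delta$ in $r$.

Near generic $t$, the point $\gamma(t,\Phi)$ lies in
\[
\{(x,y)\colon|x-\gamma_1(t,w_1)|\le\theta,\ |Q|<C\delta|\partial_yQ|\}.
\]
This set has area $O(\theta\delta)$, because $y$ is within $O(\delta)$ of a root of $Q(t,x,\cdot)$. Apply the area formula on two-dimensional slices in $s$, where the multiplicity is bounded. It shows that $\og$ is at least the order of $\theta\delta$. So $\og\ge\max(\oz,1)$.

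Finally, the value of $\Phi$ at $r=0$ is within $\varrho$ of $w_0$. So its values at generic $(w_0,\varrho,s)$ are dense in an open set, and this map is a submersion at some generic point. Choose a local analytic section $w\mapsto(w_0,\varrho,s_0)$. Then $\Phi(r,w_0(w),\varrho(w),s_0(w)+s)$ is the required cell. \qed

\subsection{Part (C)}
One implication is (A). For the other, take the subfamily and the cell $\Phi$ just constructed. The subfamily depends on $u$ and inherits the hypothesis of (C). It remains to make the cell small.

Since $\og\ge1$, the form $d\gamma_1\wedge d\gamma_2$ vanishes on the image of $s\mapsto\Phi(0,w,s)$. By hypothesis this map has rank at most $1$. If the rank is $0$, the cell is small. Otherwise, recenter at a generic point and change the coordinates $s$ so that $\Phi(0,w,s)$ depends only on $w$ and $s_1$.

The vector field $\partial_{s_1}\Phi(0,w,0)$ does not annihilate $\gamma$ identically, since a surface swept out by its integral curves would violate the hypothesis. For $i\ge2$ we have $\partial_{s_i}[\gamma(t,\Phi)]=O(r)$. As in Step 1 of Part (A), the minors that do not involve $s_1$ are therefore divisible by $r^{\og+1}$. Now replace $s_1$ by $rs_1$. The cell becomes small, $\oz$ increases by $1$, and $\og$ increases by at least $1$. So $\Gamma$ has ribbon reuse. \qed

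\subsection{Example \ref{exotic}}\label{exampleSection}
Consider the small cell
\[
z\mapsto z+rs,\qquad u_{ij}\mapsto u_{ij}+\tfrac r2(z_is_j-z_js_i).
\]
It changes $M_{ij}$ by $rz_is_j+O(r^2)$. So $\partial_s\gamma_2=(\sum_iz_it^{b_i})\,\partial_s\gamma_1+O(r^2)$, and $\og\ge3=\oz$. By Theorem \ref{classification}(A), the family admits Nikodym sets.

Suppose that $d\gamma_1\wedge d\gamma_2$ vanishes for all $t$ on a two-dimensional submanifold on which $dz$ has rank $2$. The exponent $b_i+a_j+a_l$ determines $i$ and $\{j,l\}$. Comparing coefficients gives
\[
dz_l\wedge dM_{ij}+dz_j\wedge dM_{il}=0\quad\text{for all }i,j,l.
\]
Thus $\sum_j\xi_j\,dM_{ij}$ is parallel to $\sum_j\xi_j\,dz_j$ for every $\xi\in\RR^3$. Since $dz$ has rank $2$, we get $dM_{ij}=\lambda_i\,dz_j$ for some functions $\lambda_i$. Comparing symmetric parts gives $\lambda=z$. Then $0=d(dM_{ij})=dz_i\wedge dz_j$ for all $i,j$, which is a contradiction.

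\end{document}
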